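\documentclass[12pt,a4paper]{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm, hyperref}

\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\Sg}{\Sigma}
\newcommand{\RP}{\mathbb RP}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{Least multiplicity of maps between manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f:M\to N$ be a continuous map from a closed connected $m$-manifold to an $(m+d)$-manifold. We ask how small the largest preimage of a point can be made by a homotopy of $f$.

For piecewise linear manifolds with $d\ge 2$ and $(m,d)\neq(2,2)$ we prove that every $\pi_1$-surjective map is homotopic to a map of multiplicity at most $\lfloor m/(d+1)\rfloor+1$, and that this bound is attained for all such $m$ and $d$. The case $d=m$ is Whitney's embedding theorem. We also prove that, in the metastable range, the configuration space obstruction to removing all $q$-fold points of a map to a Euclidean space is complete.
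\end{abstract}

\maketitle

\section{Introduction}

Let $f:M\to N$ be a continuous map of manifolds, with $\dim M=m$ and $\dim N=m+d$. Following Karasev~\cite{kar}, we say that pairwise distinct points $x_1,\ldots,x_q\in M$ with
$$
f(x_1)=\dots=f(x_q)
$$
form a \emph{coincident $q$-tuple}, and that the supremum of such $q$ is the \emph{multiplicity} of $f$. Our subject is the least multiplicity in the homotopy class of $f$.

For $q=2$ this is the embedding problem. Its basic result is Whitney's theorem~\cite{whi} that an $m$-manifold embeds in $\mathbb R^{2m}$, see~\cite{pwz,irw} for piecewise linear (PL) versions. For larger $q$, characteristic classes that force coincident $q$-tuples were found in~\cite{kar} and studied further in~\cite{bk}, where it is asked in which dimensions such tuples can be avoided locally. Upper bounds are scarcer. For $d=0$ Gromov~\cite[p.~447]{gro} gives maps to $\mathbb R^m$ of multiplicity at most $4m$. For $0<d<m$ the only general bound we know of is $\lfloor m/d\rfloor+1$, which comes from general position and goes back to Hurewicz~\cite{hur}. The higher Whitney trick of Mabillard, Wagner and Skopenkov~\cite{mw,sko} applies when generic maps have no coincident $(q+1)$-tuples, and it does not remove the $q$-tuples in which two points are close.

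The main result is Theorem~\ref{main} in Section~\ref{merging}. For $d\ge 2$ and $(m,d)\ne(2,2)$, every $\pi_1$-surjective map of a closed connected PL manifold is homotopic to a PL map of multiplicity at most
$$
\left\lfloor\frac{m}{d+1}\right\rfloor+1.
$$
Thus the one dimension that Whitney's theorem gains over general position can be gained for every multiplicity. For fixed $d$ this means removing about $m/(d^2+d)$ successive orders of multiple points. In Section~\ref{lower} we show that the bound is optimal for every pair $(m,d)$. Our method does not cover the codimensions $0$ and $1$.

The proof occupies Sections~\ref{merging}--\ref{proof}. In Section~\ref{proof} we also deduce that local coincident $q$-tuples can be removed from any map when $m$ is less than the degree of the leading class of~\cite{kar}, and we find the exact least multiplicity for a family of projective spaces.

In Section~\ref{complete} the same construction is applied to a different question. We show that in the metastable range a closed manifold maps to $\mathbb R^n$ without coincident $q$-tuples as soon as its configuration space admits the corresponding equivariant map.

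\section{Multiplicity of generic maps -- the approach of general position}
\label{generic}

All manifolds are PL and have no boundary, $M$ is compact, and $n=m+d$ denotes $\dim N$. We use the standard facts on triangulations, collapsing and general position from~\cite{rs,zee}. The relative interior of a simplex $\sigma$ is $\mathring\sigma$, and $*$ is the join. A set of negative dimension is empty. A PL map is \emph{nondegenerate} if its fibers are finite.

\begin{defn}
For a nondegenerate PL map $f:M\to N$ let $Z_q(f)\subset N$ be the closure of the set of points with at least $q$ preimages. Let $D(f)\subset M$ be the closure of the set of points that share their image with another point. We call $f$ \emph{admissible} if $\dim D(f)\le m-2$.
\end{defn}

By~\cite[Chapter~6]{zee}, for $d\ge1$ every continuous map can be approximated by a nondegenerate PL map $f$ with
\begin{equation}
\label{gp}
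\dim Z_q(f)\le m-(q-1)d\quad\text{for all } q\ge2.
\end{equation}
Such a map has multiplicity at most $\lfloor m/d\rfloor+1$, and it is admissible if $d\ge2$.

We also need to put a polyhedron in general position with respect to a fixed map.

\begin{lem}
\label{shift}
Let $g:K\to L$ be a simplicial map of finite complexes, $K_0\subset K$ a subcomplex, and $X\subset K$ a compact polyhedron. There is a PL homeomorphism $\theta$ of $K$, fixed on $K_0$ and taking every simplex to itself, with the following properties.

{\rm(a)} If $g$ is injective on $K_0$ and $\dim(X\cap\mathring\sigma)\le\dim g(\sigma)$ for all $\sigma\in K$, then $g\theta$ is nondegenerate on $X$.

{\rm(b)} If $g$ is nondegenerate and $2\dim(X\cap\mathring\sigma)<\dim\sigma$ for all $\sigma\notin K_0$, then $g\theta$ is injective on $X\setminus K_0$.
\end{lem}

\begin{proof}
Subdivide $K$ so that $X$ is a subcomplex. For a simplex $\alpha$ of the subdivision let $\sigma(\alpha)$ be the smallest simplex of $K$ containing it. Choose a point $p_\alpha$ in the interior of $\sigma(\alpha)$: the barycenter of $\alpha$ if $\alpha\subset K_0$, and a generic point close to this barycenter otherwise. Let $\theta$ send the barycenters to the points $p_\alpha$ and be linear on the barycentric subdivision. For small displacements this is a homeomorphism.

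(a) Let $\alpha_0<\dots<\alpha_r$ be simplices of $X$. Then $\dim g(\sigma(\alpha_i))\ge\dim\alpha_i\ge i$. Hence $g(p_{\alpha_i})$ is not in the affine hull of the preceding $i$ images, by genericity if $\alpha_i\not\subset K_0$ and by injectivity otherwise.

(b) Suppose $g\theta(x)=g\theta(x')$ for distinct points $x\in\mathring\alpha$, $x'\in\mathring\alpha'$ of $X\setminus K_0$, with $\dim\alpha\ge\dim\alpha'$. The simplices $\sigma(\alpha)$ and $\sigma(\alpha')$ are distinct and have the same image, so $\alpha\neq\alpha'$ and $\dim\alpha+\dim\alpha'<\dim\sigma(\alpha)$. The point $p_\alpha$ enters $\theta(x)$ with a positive coefficient and does not enter $\theta(x')$. So, once the other points are fixed, the equation determines $p_\alpha$ as a semialgebraic function of $(x,x')$. A generic $p_\alpha$ is not a value of this function.
\end{proof}

\section{Lower bounds and parallel hypersurfaces}
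\label{lower}

Let $K^q(M)\subset M^q$ be the space of $q$-tuples of pairwise distinct points, with the free action of the permutation group $\Sg_q$. Pulling back the equivariant class dual to the thin diagonal of $N^q$ gives the class
$$
s_q(f)\in H^{n(q-1)}(K^q(M)/\Sg_q;\mathbb Z_2)
$$
of~\cite[Section~3]{kar}. It depends only on the homotopy class of $f$, and it vanishes if $f$ has no coincident $q$-tuples.

\begin{thm}
\label{sharp}
For all $m\ge2$ and $d\ge1$ there are a closed connected $m$-manifold $M$ and a $\pi_1$-surjective map $f:M\to\RP^{m+d}$ such that every continuous map homotopic to $f$ has multiplicity at least $r=\lfloor m/(d+1)\rfloor+1$.
\end{thm}

\begin{proof}
Put $N=\RP^n$, let $u$ generate $H^1(N;\mathbb Z_2)$, and let $H=\RP^{m-1}\subset N$. The class dual to $H$ is $u^{d+1}$.

Suppose first that $d+1$ does not divide $m$, so that $r(d+1)\le n$. Let $f$ be the projection of $M=H\times S^1$ onto $H\subset N$. If $g$ is homotopic to $f$, then $u^{d+1}$ vanishes on $N\setminus g(H\times\{t\})$ for every $t$. Since $u^{r(d+1)}\ne0$, no $r$ of these open sets cover $N$. So the images of $r$ disjoint copies of $H$ have a common point.

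Now let $m=(r-1)(d+1)$ and $M=(H\times S^1)\mathbin\#\RP^m$. Pinch $M$ to a wedge and define two maps $f_0,f_1:M\to N$. Both are the projection on $H\times S^1$. On $\RP^m$ the map $f_0$ is constant and $f_1$ is the standard inclusion. It suffices to show that $s_r(f_0)\ne s_r(f_1)$.

Take disjoint slices $H_1,\ldots,H_{r-1}$ of the form $H\times\{t\}$, away from the second summand. For a Riemannian metric and a small $\epsilon$ put
$$
W=\{(x_0,\ldots,x_{r-1})\in M\times H_1\times\dots\times H_{r-1} : \dist(x_0,x_i)\ge2\epsilon\text{ for } i\ge 1\}.
$$
This is a compact manifold of dimension $m+(r-1)(m-1)=n(r-1)$. On the $i$-th part of its boundary $x_0=\exp_{x_i}(2\epsilon v)$ for a unit vector $v$. Deform the map $W\to K^r(M)/\Sg_r$ near this part by sliding the pair $(x_0,x_i)$ to $(\exp_{x_i}(\epsilon v),\exp_{x_i}(-\epsilon v))$. On the boundary the map becomes invariant under the free involution $v\mapsto-v$. Dividing the boundary by this involution, we get a closed manifold $\overline W$ mapped to $K^r(M)/\Sg_r$.

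The values of $s_r(f_0)$ and $s_r(f_1)$ on $\overline W$ are intersection numbers with the diagonal. The two maps differ only where $x_0$ lies in the second summand. So the difference of the values is the intersection number of $\RP^m\times H^{r-1}$ with the diagonal of $N^r$, which equals $\langle u^d\,u^{(r-1)(d+1)},[N]\rangle=1$.
\end{proof}

\section{The upper bound -- merging the sheets over a polyhedron}
\label{merging}

We will prove that these examples are the worst possible.

\begin{thm}
\label{main}
Let $M$ be a closed connected PL $m$-manifold and $N$ a connected PL $(m+d)$-manifold, where $d\ge2$ and $(m,d)\ne(2,2)$. Every continuous map $M\to N$ that is surjective on $\pi_1$ is homotopic to a PL map of multiplicity at most $\lfloor m/(d+1)\rfloor+1$.
\end{thm}

The plan is to modify a generic map $f$ so that some of its sheets over $Z=Z_q(f)$ merge. In this section the merging is done abstractly. A \emph{polyhedron over $Z$} is a compact polyhedron $A$ with a nondegenerate PL map $A\to Z$.

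\begin{defn}
Let $B\subset Z$ be a PL $j$-ball and $B_0\subset\partial B$ a PL $(j-1)$-ball, empty if $j=0$. Let $u,v:B\to A$ be two PL sections such that $u(y)=v(y)$ if and only if $y\in B_0$. Gluing $u(y)$ to $v(y)$ for all $y\in B$ gives a new polyhedron over $Z$. We call this an \emph{elementary identification}.
\end{defn}

Up to homotopy, an elementary identification attaches an arc when $j=0$ and changes nothing when $j>0$. This is why only $\pi_1$ enters Theorem~\ref{main}. The next lemma is in the spirit of the connectivity estimates for spaces of finite subsets~\cite{tuf}.

\begin{lem}
\label{merge}
Let $Z$ be a compact polyhedron with $\dim Z\le k$. Every polyhedron $A$ over $Z$ can be turned by finitely many elementary identifications into one whose fibers have at most $k+1$ points.
\end{lem}

\begin{proof}
Make $A\to Z$ simplicial. For $j=0,1,\ldots,k$ we make identifications over the open $j$-simplices only, so that the fibers there get at most $j+1$ points. For $j=0$ we identify all preimages of each vertex.

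Let $\tau$ be a $j$-simplex with $j\ge1$. The simplices originally lying over $\tau$ give sections $s_1,\ldots,s_Q$ of the current polyhedron over $\tau$, and we may assume $Q\ge2$. They are distinct over $\mathring\tau$ and take at most $j$ values over each $z\in\partial\tau$. Choose a collar $\partial\tau\times[0,Q]\subset\tau$ with $\partial\tau=\partial\tau\times\{0\}$, and let $\tau_i$ be the ball obtained from $\tau$ by removing $\partial\tau\times[0,i)$. We identify

(i) $s_i(z,t)$ with $s_l(z,t)$, whenever $t\le i<l$ and $s_i(z)=s_l(z)$;

(ii) $s_i(y)$ with $s_Q(y)$, whenever $i<Q$ and $y\in\tau_{i+1}$.

Consider a point $(z,t)$ of the collar. The sections with $i\ge t$, which include $s_Q$, now take at most $j$ values there. Those with $i+1\le t$ agree with $s_Q$. At most one index is left, so the fiber has at most $j+1$ points. Over $\tau_Q$ it has one point.

It remains to split (i) and (ii) into elementary identifications. Triangulate $\partial\tau$ so that the sets $\{s_i=s_l\}$ are subcomplexes. Take $i=Q-1,\ldots,1$ in turn. For each $i$ run, in order of increasing dimension, through the simplices $\beta$ on which $s_i=s_l$ for some $l>i$, and glue $s_i$ to such an $s_l$ over $B=\beta\times[0,i]$. At that moment (i) holds for all pairs of indices greater than $i$, and the proper faces of $\beta$ have been treated. Therefore $s_i$ and $s_l$ agree on
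$$
B_0=(\beta\times\{0\})\cup(\partial\beta\times[0,i]).
$$
Over $B\setminus B_0$ the section $s_i$ has not yet been glued to anything. So this identification is elementary.

After (i), the section $s_i$ is still not glued to anything over $\tau_{i+1}$. Identify this ball with a simplex and choose a full flag of faces $F_0\subset\dots\subset F_j$. Gluing $s_i$ to $s_Q$ successively over $F_0,\ldots,F_j$ gives (ii) by elementary identifications.
\end{proof}

\section{Shrinking collapsible fibers}
\label{shrinking}

Penrose, Whitehead and Zeeman~\cite{pwz} remove an isolated double point by joining its preimages with an arc, spanning the image loop with a disc, and coning the map on regular neighborhoods; see also~\cite{irw}. We need this coning in families, and obtain it from Cohen's dual cells~\cite{coh}.

\begin{defn}
For a PL map $g:C\to Z$ of compact polyhedra let $R(g)$ be the space of connected components of its fibers.
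\end{defn}

If $g$ is simplicial, then $R(g)$ is glued from copies of the simplices $\tau$ of $Z$, one for each component of $g^{-1}(\mathring\tau)$. So $R(g)$ is a polyhedron over $Z$.

\begin{lem}
\label{cone}
Let $f:M\to N$ be admissible, $T\subset N$ a compact polyhedron containing $Z_q(f)$, and $\pi:T\to Z$ a PL surjection with $\dim Z\le m-2$. Suppose that the fibers of $\pi$ and the components of the fibers of $\pi f:f^{-1}(T)\to Z$ are collapsible.

Then there are an admissible map $f'$ homotopic to $f$ and a PL embedding $Z\subset N$ such that $Z_q(f')\subset Z$ and $(f')^{-1}(Z)$ is isomorphic to $R(\pi f)$ over $Z$.
\end{lem}

\begin{proof}
Triangulate a compact neighborhood of $f(M)\cup T$ in $N$ so that $T$ is a full subcomplex whose simplicial neighborhood lies in the interior, and so that $\pi$ is simplicial. Extend $\pi$ to a map $P$ from $N$ to the cone on $Z$ by sending all other vertices, and the rest of $N$, to the apex. Then $P^{-1}(Z)=T$. Subdivide so that $f$ and $P$ are both simplicial, and choose derived subdivisions for which they remain simplicial.

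For a simplex $\tau$ of the cone, with center $\hat\tau$ and dual cell $\tau^*$, put
$$
U_\tau=P^{-1}(\tau^*),\qquad V_\tau=f^{-1}(U_\tau).
$$
Let $\tau\subset Z$. By~\cite[\S5]{coh}, $U_\tau$ is a compact manifold of dimension $n-\dim\tau$ with boundary $\bigcup_{\tau'>\tau}U_{\tau'}$, and it collapses to $P^{-1}(\hat\tau)$. The same holds for $V_\tau$ and $Pf$, with $m$ in place of $n$. A collapsible manifold is a ball, so $U_\tau$ is a ball and $V_\tau$ is a disjoint union of balls.

Put $f'=f$ on all $V_\tau$ with $\tau\not\subset Z$. The corresponding $U_\tau$ miss $T$, so their points have fewer than $q$ preimages. Then take the simplices $\tau\subset Z$ in order of decreasing dimension. The map $f':\partial V_\tau\to\partial U_\tau$ is already defined. Represent $U_\tau$ and each component of $V_\tau$ as cones on their boundaries, and extend $f'$ conically. The result is nondegenerate, and it is homotopic to $f$ because these $U_\tau$ are contractible.

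Embed $Z$ in $N$ by the same induction, sending $\hat\tau$ to the apex of $U_\tau$ and extending conically over the dual cell of $\tau$ in $Z$. An interior point of $U_\tau$ other than the apex has as many preimages as its radial projection to $\partial U_\tau$. By induction, $Z_q(f')\subset Z$.

Also by induction, $(f')^{-1}(Z)$ is the order complex of the set of all components of all $V_\tau$ with $\tau\subset Z$, ordered by inclusion. These components correspond to the simplices of $R(\pi f)$, and the inclusions correspond to the face relations. So this complex is a derived subdivision of $R(\pi f)$.

Finally, we check that the double points of $f'$ in $V_\tau$ form a set of dimension at most $m-\dim\tau-2$. For $\tau\not\subset Z$ this holds because $D(f)$ is a subcomplex and $\dim(\sigma\cap V_\tau)\le\dim\sigma-\dim\tau$ for every simplex $\sigma$ of $M$. Coning preserves the estimate, since $\dim\tau\le m-2$ for $\tau\subset Z$. Hence $f'$ is admissible.
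\end{proof}

\section{Realization of elementary identifications}
\label{realization}

When two sheets are merged, other sheets of $f$ may be dragged onto $Z$. The next lemma confines this effect to a subset of smaller dimension.

\begin{lem}
\label{realize}
Let $M$ be connected, $d\ge2$, $q\ge 2$, $(d,q)\ne(2,2)$, and $2k+2<m$. Let $f:M\to N$ be admissible and $\pi_1$-surjective, and let $Z\subset N$ be a compact polyhedron with $Z_q(f)\subset Z$ and $\dim Z\le k$. Let $A'$ be obtained from $A=f^{-1}(Z)$ by an elementary identification.

Then there are an admissible map $f'$ homotopic to $f$ and a new PL embedding $Z\subset N$ such that $Z_q(f')\subset Z$, and $(f')^{-1}(Z)$ contains a copy of $A'$ over $Z$ whose complement has dimension at most $k-1$.
\end{lem}

\begin{proof}
Let the identification be given by $u,v:B\to A$, with $j=\dim B\le k$. We regard $B_0$ as a simplex and $B$ as $B_0*w$. Let $\Delta$ be a triangle with vertex $w$, and $I$ the arc obtained by cutting $\partial\Delta$ at $w$. Put
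$$
C=B_0*I,\qquad E=B_0*\partial\Delta,\qquad T_0=B_0*\Delta .
$$
Then $B\subset E\subset T_0$, and $C$ is $E$ cut open along $B$.

\emph{Step 1: embedding $C$ in $M$.} The sections $u$ and $v$ form an embedding $B_0*\partial I\to M$. If $j\ge1$, it extends to a map of $C$, because $B_0*\partial I$ is a retract of $C$. If $j=0$, we join the two points by a path. Since $f$ is $\pi_1$-surjective, we can choose this path so that its image loop is null-homotopic.

Make $f$ simplicial with $Z$ a subcomplex. As $2k+2<m$, general position turns our map into an embedding $C\subset M$ with $C\cap A=B_0*\partial I$ and
$$
\dim(C\cap\mathring\sigma)\le j+1+\dim\sigma-m\quad\text{for all simplices }\sigma\not\subset A.
$$
Twice the right-hand side is less than $\dim\sigma$. By Lemma~\ref{shift}(b) we may assume, keeping these properties, that $f$ is injective on $C\setminus A$. Then $f(C)$ is a copy of $E$ that meets $Z$ in $B$. Since $f$ is admissible,
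\begin{equation}
\label{double}
\dim\bigl((C\setminus A)\cap D(f)\bigr)\le j-1.
\end{equation}

\emph{Step 2: embedding $T_0$ in $N$.} The inclusion $E\subset N$ extends to a map of $T_0$. For $j\ge1$ this is because $E$ is contractible, and for $j=0$ by the choice of the path. As $2k+4<n$, we can make the extension an embedding with $T_0\cap Z=B$. We can also put each open face of $T_0$ outside $E$ in general position with respect to $f(M)$ and $f(D(f))$.

Consider the unwanted preimages and their image:
$$
X=f^{-1}(T_0)\setminus(C\cup A),\qquad Y=f(X).
$$
By~(\ref{double}), $\dim(Y\cap E)\le j-1$. Each open face outside $E$ meets $Y$ in codimension at least $d$, and $\dim T_0=j+2$. Since $\overline Y\setminus Y$ has smaller dimension than $Y$, we obtain
\begin{equation}
\label{extra}
\dim X=\dim\overline Y\le\max(j-1,\,j+2-d)\le j,\qquad \dim(\overline Y\cap\partial T_0)\le j-1.
\end{equation}

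\emph{Step 3: the projection to $Z$.} Let $\pi_0:T_0\to B$ be the simplicial retraction that sends $\Delta$ to $w$. We claim that there is a PL homeomorphism $\theta$ of $T_0$, fixed on $B$ and preserving $E$, such that $\pi_0\theta$ is nondegenerate on $\overline Y$.

For $j=0$ the set $\overline Y$ is finite, so let $j\ge1$. Consider the faces $\beta*\delta$ of $T_0$, where $\beta$ is a possibly empty face of $B_0$ and $\delta$ is a nonempty face of $\Delta$. To apply Lemma~\ref{shift}(a), we need $\overline Y$ to meet the interior of $\beta*\delta$ in codimension at least $\dim\delta$. For $\beta=B_0$ this follows from $\dim\overline Y\le j$.

The other faces form the $(j+1)$-ball $G=\partial B_0*\Delta$. Those with $\dim\delta\le1$ lie in the $j$-sphere $\partial G$, and those with $\delta=\Delta$ have their interiors in the interior of $G$. We know that $\dim(\overline Y\cap G)\le j-1$. So general position, applied first in $\partial G$ and then inside $G$, achieves the required codimensions by a homeomorphism of $G$ fixed on $B\cap G$. The triple $(T_0,E,B)$ is the cone over $(G,\partial G,B\cap G)$ from an interior point of $B_0$, so this homeomorphism extends conically to $T_0$. Now Lemma~\ref{shift}(a), with $K_0=B$, proves the claim.

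Put $T=Z\cup T_0$, and let $\pi:T\to Z$ be the identity on $Z$ and $\pi_0\theta$ on $T_0$. For $y\notin B\setminus B_0$ the fiber $\pi^{-1}(y)$ is a point. For $y\in B\setminus B_0$ it is a disc that meets $E$ in its boundary circle. Since $\theta|_E$ lifts to $C$, the preimage of this circle in $C$ is an arc from $u(y)$ to $v(y)$. The rest of $(\pi f)^{-1}(y)$ is finite.

So Lemma~\ref{cone} applies. The image of $A$ in $R(\pi f)$ is $A'$, and the complement of $A'$ is a copy of $X$. By~(\ref{extra}) the proof is finished unless $d=2$ and $j=k$.

\emph{Step 4: the case $d=2$, $j=k$.} Here $q\ge3$. We change the construction of Lemma~\ref{cone} on the top-dimensional simplices, so that the unwanted sheets are not dragged along.

Put $L=f(D(f))$. This polyhedron has codimension at least $4$ in $N$, and $\dim(L\cap T_0\setminus B)\le k-1$ by Steps~1 and~2. Choose the triangulations in Lemma~\ref{cone} so that all polyhedra considered above are subcomplexes. Let $\tau\subset B$ be a $k$-simplex and $y=\hat\tau$. By dimension, the disc $\pi^{-1}(y)$ meets $L$ only at $y$. Hence every simplex of $L$ whose image under $P$ contains $\tau$ has $\tau$ as a face. It follows that $L\cap U_\tau$ is the dual cone of $\tau$ in $L$, with apex $y$ and base $L\cap\partial U_\tau$.

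By Lickorish's theorem~\cite{lic}, a cone that is PL embedded in a ball in codimension at least $3$, and meets the boundary exactly in its base, is ambient isotopic relative to the boundary to the standard cone on that base. So we may choose the cone structure on $U_\tau$ with apex $y$ and with $L\cap U_\tau$ as a subcone.

Call a component of $V_\tau$ \emph{extra} if it collapses to a point of $X\cap(\pi f)^{-1}(y)$. Such a point is not in the subcomplex $D(f)$, so the whole component misses $D(f)$. Thus $f$ embeds the union of the extra components in $U_\tau\setminus L$.

On the other components of $V_\tau$ define $f'$ conically, as before. Their double points are mapped into $L$. On the extra components let $f'$ be $f$, followed by a small isotopy of $U_\tau$, fixed on the boundary, that puts them in general position with respect to the coned components. Their images still miss $L$.

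Now the points of $U_\tau\cap L$ other than $y$ have fewer than $q$ preimages, and the points of $U_\tau\setminus L$ have at most $2<q$ preimages. The double points still have codimension at least $2$ in $V_\tau$. The rest of the proof of Lemma~\ref{cone} is unchanged, except that the extra components no longer hit the apex. So $(f')^{-1}(Z)$ is $R(\pi f)$ with the open $k$-simplices coming from $X$ removed.
\end{proof}

\section{Proof of Theorem~\ref{main} and some corollaries}
\label{proof}

Put $q=\lfloor m/(d+1)\rfloor+2$ and $k_0=m-(q-1)d$. Since $(q-1)(d+1)>m$, we have
$$
k_0\le q-2.
$$
By~(\ref{gp}) the given homotopy class contains an admissible map $f$ with $\dim Z_q(f)\le k_0$. If $k_0<0$, there is nothing to prove. If $k_0\ge0$, then $(d,q)\ne(2,2)$, since otherwise $m=2$. Therefore
$$
m-2k_0=(q-1)d-k_0\ge(q-1)(d-1)+1\ge3,
$$
and Lemma~\ref{realize} applies for every $k\le k_0$.

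Suppose that $Z=Z_q(f)$ has dimension $k$ with $0\le k\le k_0$. Lemma~\ref{merge} gives a sequence of elementary identifications
$$
f^{-1}(Z)=A_0\to A_1\to\dots\to A_s
$$
such that the fibers of $A_s$ have at most $k+1\le q-1$ points.

We construct admissible maps $f_0=f,f_1,\ldots,f_s$ in the same homotopy class, each with its own embedding $Z\subset N$. We require that $Z_q(f_i)\subset Z$ and that $f_i^{-1}(Z)$ contain $A_i$ with complement of dimension at most $k-1$. An elementary identification of $A_i$ is also an elementary identification of $f_i^{-1}(Z)$, so Lemma~\ref{realize} produces $f_{i+1}$ from $f_i$.

A point with at least $q$ preimages under $f_s$ lies in $Z$ and has a preimage outside $A_s$. Hence $\dim Z_q(f_s)\le k-1$. After at most $k_0+1$ such rounds the set $Z_q$ is empty. This proves Theorem~\ref{main}.\qed

\medskip
For the local multiplicity no assumption on $\pi_1$ is needed.

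\begin{cor}
Let $M$ and $N$ be as in Theorem~\ref{main}, and let $m<(q-1)(d+1)$. Every continuous map $f:M\to N$ is homotopic to a PL map that has no coincident $q$-tuples of sufficiently small diameter.
\end{cor}

\begin{proof}
Lift $f$ to the covering of $N$ that corresponds to $f_*\pi_1(M)$, apply Theorem~\ref{main} there, and project back.
\end{proof}

The number $(q-1)(d+1)$ is the degree of the leading characteristic class of~\cite{kar}. By~\cite[Theorem~1]{kar}, for $q$ a power of two, arbitrarily small coincident $q$-tuples exist if the Stiefel--Whitney classes of $f^*TN-TM$ vanish above degree $d+1$ and $w_{d+1}^{q-1}\ne0$. The map $\RP^{m-1}\times S^1\to\RP^{m+d}$ of Section~\ref{lower} has total class $(1+u)^{d+1}$. So for such $q$ the conclusion of the corollary fails in every dimension $m>(q-1)(d+1)$.

Next we take Euclidean targets, where every map is $\pi_1$-surjective.

\begin{cor}
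Let $d\ge2$, and suppose that $q=\lfloor(2^l-1)/(d+1)\rfloor\ge2$ is a power of two. Then the least multiplicity of a continuous map
$$
\RP^{2^l-2-d}\to\mathbb R^{2^l-2}
$$
is exactly $q$.
\end{cor}

\begin{proof}
The upper bound is Theorem~\ref{main}. By~\cite[Theorem~3]{kar} every such map has multiplicity at least $q$ if $q$ is a power of two with $q(d+1)<2^l-1$. This inequality is strict here because $q$ is even.
\end{proof}

For example, the least multiplicity of a map $\RP^{24}\to\mathbb R^{30}$ is $4$.

\begin{cor}
Let $\mu(m,d)$ be the least number such that every closed connected PL $m$-manifold has a continuous map to $\mathbb R^{m+d}$ of multiplicity at most $\mu(m,d)$. For every odd $d\ge3$,
$$
\lim_{m\to\infty}\frac{\mu(m,d)}{m}=\frac1{d+1}.
$$
\end{cor}

\begin{proof}
By Theorem~\ref{main} only a lower bound is needed. For an odd prime $p$ let $\alpha_{p,i}$ be the $i$-th elementary symmetric function of the $(p-1)$-th powers of the Pontryagin roots, taken modulo $p$. By~\cite[Theorem~4]{kar}, a coincident $p$-tuple exists if $\alpha_{p,i}(f^*TN-TM)\ne0$ and $2i\ge d+1$.

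Take $2i=d+1$, the largest prime $p\le m/(d+1)$, and $M=(\mathbb CP^p)^i\times(S^1)^{m-2pi}$. For large $m$ the prime is odd, and the total class of $-T\mathbb CP^p$ is $(1+x^{p-1})^{-p-1}=1-x^{p-1}$. So $\alpha_{p,i}(-TM)=\pm(x_1\cdots x_i)^{p-1}\ne0$ and $\mu(m,d)\ge p$. The prime number theorem finishes the proof.
\end{proof}

\section{Completeness of the configuration space obstruction}
\label{complete}

A map $f:M\to\mathbb R^n$ without coincident $q$-tuples gives a $\Sg_q$-equivariant map
\begin{equation}
\label{equiv}
K^q(M)\to(\mathbb R^n)^q\setminus\Delta(\mathbb R^n),
\end{equation}
where $\Delta(\mathbb R^n)$ is the thin diagonal. The lower bounds for Euclidean targets in~\cite{kar,bk} are obstructions to such a map. For $q=2$ the converse holds in the metastable range by Weber's theorem~\cite{web}. For general $q$ the following is known.

\begin{thm*}[Mabillard--Wagner~\cite{mw}, Skopenkov~\cite{sko}]
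Let $K$ be a finite $m$-dimensional complex and $qn\ge(q+1)m+3$. Suppose that the union of the products of $q$ pairwise disjoint simplices of $K$ has a $\Sg_q$-equivariant map to $(\mathbb R^n)^q\setminus\Delta(\mathbb R^n)$. Then there is a map $K\to\mathbb R^n$ under which no $q$ pairwise disjoint simplices have a common image point.
\end{thm*}

For manifolds, Lemma~\ref{cone} removes the remaining coincident $q$-tuples. The scheme of treating distant points first and nearby points afterwards is that of~\cite{web}.

\begin{thm}
Let $M$ be a closed PL $m$-manifold, $q\ge2$, and $qn\ge(q+1)m+3$. There is a continuous map $M\to\mathbb R^n$ of multiplicity less than $q$ if and only if there is an equivariant map~{\rm(\ref{equiv})}. In this case the map $M\to\mathbb R^n$ can be chosen PL.
\end{thm}

\begin{proof}
Suppose that~(\ref{equiv}) exists. Realize $M$ as a polyhedron in a coordinate space with the maximum norm, and choose $\epsilon>0$ so that the closed $q\epsilon$-neighborhood of $M$ retracts to $M$. Apply the quoted theorem to a triangulation of mesh less than $\epsilon/2$. Its conclusion survives small perturbations, so we get a nondegenerate PL map $f$ that satisfies~(\ref{gp}) and in which every coincident $q$-tuple has two points at distance less than $\epsilon$.

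The dimension assumption says $qd\ge m+3$. So $f$ has multiplicity at most $q$, and $Z=Z_q(f)$ has dimension at most $k=m-(q-1)d\le d-3$. We may assume $k\ge0$. Then $d\ge3$, $m\ge2k+3$, and $n\ge2k+6$.

Put $A=f^{-1}(Z)$. Let $a:A\to S$ be the quotient by the equivalence relation generated by identifying any two points of one fiber at distance at most $\epsilon$. The relation is closed and polyhedral, so $S$ is a polyhedron over $Z$, and its fibers have at most $q-1$ points. The fibers of $a$ have diameter at most $q\epsilon$. Make $a$ simplicial, send each vertex of $S$ to one of its preimages, extend linearly, and retract to $M$. This shows that the inclusion $A\subset M$ factors through $a$ up to homotopy.

The simplicial mapping cylinder of $a$ is a polyhedron $C\supset A$ of dimension at most $k+1$, with a PL map $C\to S$ that extends $a$ and has collapsible fibers~\cite{coh}. By the previous paragraph, the inclusion of $A$ extends to a map $C\to M$. Since $2k+2<m$ and $k+1<d$, we can make it an embedding with $C\setminus A$ disjoint from $D(f)$. Then $C\to S\to Z$ descends to a PL map $f(C)\to Z$.

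Let $T\supset f(C)$ be the simplicial mapping cylinder of this last map, with projection $\pi:T\to Z$. Since $\dim T\le k+2<d$ and $2k+4<n$, the inclusion of $f(C)$ extends to an embedding $T\subset\mathbb R^n$ with $T\cap f(M)=f(C)$. Then $f^{-1}(T)=C$, the hypotheses of Lemma~\ref{cone} hold, and $R(\pi f)=S$. The map $f'$ given by that lemma has fewer than $q$ preimages over every point.
\end{proof}

\end{document}
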